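# Conjugacy and roots in affine Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the conjugacy problem and the root problem in every Artin group of affine type. We prove that these groups are semihyperbolic, and that the shortest length in a conjugacy class is bounded linearly by the translation number. The proofs combine S. J. Lee's cyclic product construction with new twist coordinates on the infinite-type Garside groups of McCammond and Sulway.

## 1. Introduction

Let $A$ be an irreducible Artin group of affine (Euclidean) type. Fix a finite generating set, with word length $|\cdot|$, and let $t(g)=\lim |g^n|/n$ be the translation number.

**Previous results.** In all types, McCammond and Sulway [MS] solved the word problem and proved that $A$ is torsion-free. Paolini and Salvetti [PS] proved the $K(\pi,1)$ conjecture, and Calvez [Ca] proved acylindrical hyperbolicity.

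The conjugacy problem was solved in types $\tilde A_n$ and $\tilde C_n$ through their relation to braid groups [CP, CC, Fr], and in type $\tilde G_2$ by two-dimensional methods [HO]. In type $\tilde A_n$, biautomaticity and rationality of translation numbers are also known [CP, HH]. The other affine types were explicitly left open in [Fr].

**New results.**

**Theorem A.** *The conjugacy problem in $A$ is solvable, in time $2^{O(n)}$ for words of length at most $n$. There is also an algorithm that, given $g\in A$ and $m\ge2$, decides whether $g$ has an $m$-th root and finds one if so.*

**Theorem B.** *The group $A$ is semihyperbolic.*

This means that there is an equivariant family of paths $c_{xy}:\mathbb N\to A$ from $x$ to $y$, uniformly quasigeodesic until they become constant, such that $d(c_{xy}(t),c_{x'y'}(t))$ is uniformly bounded when $d(x,x'),d(y,y')\le1$. Consequently $A$ has at most quadratic Dehn function, its centralizers of finite sets are finitely generated, and its finitely generated abelian subgroups are undistorted [AB; BH, III.Γ.4].

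**Theorem C.** *There is a constant $C$ such that, for all $g\in A$,*
$$t(g)\le\min_{x\in A}|x^{-1}gx|\le C\,t(g)+C .$$
*The group $A$ is strongly translation discrete: $t(g)>0$ for $g\neq 1$, and only finitely many conjugacy classes have $t$ below any given bound.*

To my knowledge, all three theorems are new in types $\tilde B_n,\tilde D_n,\tilde E_6,\tilde E_7,\tilde E_8$ and $\tilde F_4$. The proofs are uniform. The free group $\tilde A_1$ is classical, and we exclude it from now on.

**Method.** Lee [Lee] studies a Garside group $G$ through $\mathbb Z\ltimes G^n$. He spreads a long element over $n$ cyclically permuted coordinates, and then uses canonical lattice operations that respect the cyclic symmetry. His conclusions require finitely many simple elements. An affine Artin group embeds in a Garside group with infinitely many, so bounding Garside length leaves infinitely many possibilities.

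We show that the missing information is measured by *twist coordinates*, modelled on the annular projections of Masur and Minsky [MM]. They are compatible with meets (Lemma 4), and this lets us carry out Lee's method in §7. The main technical step is Proposition 3.

We write $a\approx b$ if $|a-b|$ is bounded by a constant depending only on the group and on fixed choices. The letter $C$ denotes such constants.

## 2. The Garside overgroup

Let $W$ be the affine Coxeter group, acting on Euclidean space $\mathbb E$, and let $w=r_1\cdots r_N$ be a Coxeter element. An isometry is *elliptic* if it fixes a point.

McCammond and Sulway embed $A$ in a Garside group $G$ of infinite type, with positive monoid $G^+$ and Garside element $\Delta\in A$. The relation $x\le y\iff x^{-1}y\in G^+$ is a lattice order. It is invariant under left multiplication, and under right multiplication by $\Delta^{\pm1}$. The *simple* elements are those of $P=[1,\Delta]$. For $s\in P$ put $\partial s=s^{-1}\Delta$. As usual,
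$$\inf g=\max\{j:\Delta^j\le g\},\qquad \sup g=\min\{j:g\le\Delta^j\},\qquad \operatorname{len}=\sup-\inf .$$
On $G^+$, the map $H(x)=x\wedge\Delta$ satisfies $H(xy)=H(xH(y))$.

The *normal sequence* from $x$ to $y$ is
$$y_j=x\Delta^j\wedge y\qquad(j\in\mathbb Z).$$
Put $m=\inf(x^{-1}y)$ and $M=\sup(x^{-1}y)$. The step $y_j^{-1}y_{j+1}$ is $\Delta$ for $j<m$ and is $1$ for $j\ge M$. The other steps are the normal form factors of $x^{-1}y$, which lie in $P\setminus\{1,\Delta\}$. For $m\le j\le M$,
$$\inf(x^{-1}y_j)=m,\qquad \sup(x^{-1}y_j)=j,\qquad \inf(y_j^{-1}y)=0. \tag{1}$$
Also $y_j=y_a\Delta^{j-a}\wedge y_b$ whenever $a\le j\le b$.

We use the following results of [MS]; see Theorems A–C and 9.6 and §§3–7 there, particularly Lemma 7.2 and Proposition 7.6. Our $G,A,F,D$ are their $C_w,W_w,F_w,D_w$.

**(M1)** $G=A*_DF$ and $P=P_A\cup P_F$, with $P_A\subset A$ and $P_F\subset F$. The map $A\to W$ extends to a homomorphism $G\to\operatorname{Isom}(\mathbb E)$ that is injective on $P$ and sends $\Delta$ to $w$. It identifies $P_A$ with the set of prefixes of shortest reflection factorizations of $w$.

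**(M2)** $F=F_1\times\dots\times F_k$, where $F_i$ is the Artin group of type $B_{n_i}$, $n_i\ge2$, with its dual Garside structure and Garside element $\Delta_i$. The set $P_F$ is the finite product of their sets of simple elements, and $\Delta=\Delta_1\cdots\Delta_k$. The atoms of $F_i$ map either to reflections of $W$ or to nontrivial translations. The winding homomorphism $\nu_i:F_i\to\mathbb Z$ is $0$ on the former, and $1$ on the latter and on $\Delta_i$. Finally, $D=\{\nu_1=\dots=\nu_k\}$.

**(M3)** Call the elements of $P\setminus P_F$ *moving*. If $s$ is moving, then $s$ and $\partial s$ are elliptic. In any factorization of $s$ into simple elements, all factors lie in $P_A$ and their reflection lengths add.

We also recall the standard description of $F_i$, omitting the index $i$. It is the braid group of $n$ points, numbered modulo $n$, on the core circle of an annulus. Let $\sigma_p$ be the half twist of the adjacent points $p-1,p$. Then $\Delta\sigma_p\Delta^{-1}=\sigma_{p+1}$, and $\Delta^n$ is central. The reflection atoms are
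$$h(a,b)=u\sigma_bu^{-1},\qquad u=\sigma_{a+1}\cdots\sigma_{b-1},\qquad 0<b-a<n .$$
They obey the noncrossing rule for type $B$ partitions:

**(NC)** If $h(a,b)h(a',b')$ is simple, then either $a\le a'<b'<b$ after translating $(a',b')$ by a multiple of $n$, or neither $a'$ nor $b'$ lies in $[a,b)+n\mathbb Z$.

Put $\nu=\nu_1$. Choose $e>0$, divisible by every $n_i$, such that $w^e$ is a translation. This translation is nontrivial, since $w$ has infinite order. The element $z=\Delta^e$ is central in $F$.

## 3. Heights

Let $V$ be the geometric representation of $W$, with simple roots $\alpha_1,\dots,\alpha_N$ and symmetric form normalized by $(\alpha_i,\alpha_i)=2$. Identify $V$ with the space of affine functions on $\mathbb E$. The constant function $\delta=1$ spans the radical and has positive coordinates.

For elliptic $s\in W$, let $V_s$ be the space of functions vanishing on $\operatorname{Fix}(s)$. It does not contain $\delta$. The roots of any shortest reflection factorization of $s$ form a basis of $V_s$. In particular, all factors of a moving simple element $s$ lie in the finite pointwise stabilizer of $\operatorname{Fix}(s)$.

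Define the nondegenerate *Euler form* by letting $\langle\alpha_i,\alpha_j\rangle$ be $0$, $1$ or $(\alpha_i,\alpha_j)$ according as $i<j$, $i=j$ or $i>j$. Its symmetrization is $(\cdot,\cdot)$. Writing $r_\beta$ for the reflection with root $\beta$, we have
$$w=r_{\beta_1}\cdots r_{\beta_N}\ \Longrightarrow\ (\beta_i)\text{ is a basis and }\langle\beta_i,\beta_j\rangle=0\text{ for }i<j. \tag{2}$$
Indeed, Hurwitz moves preserve this property, and they act transitively on these factorizations [IS].

If $u=r_{i+1}\cdots r_Nx$, then $\langle wx,\alpha_i\rangle=\langle r_iu,\alpha_i\rangle=-\langle\alpha_i,u\rangle=-\langle\alpha_i,x\rangle$. Hence
$$\langle wx,y\rangle=-\langle y,x\rangle,\qquad (x,y)=\langle x-wx,y\rangle. \tag{3}$$
So $w$ preserves the Euler form, and its fixed space is $\mathbb R\delta$. Write
$$w^ex=x+\theta(x)\delta .$$
The space of $w$-invariant linear forms is one-dimensional, so $\theta$ is a nonzero multiple of $\langle\cdot,\delta\rangle=-\langle\delta,\cdot\rangle$. Call a root *horizontal* if $\theta$ vanishes on it, and *vertical* otherwise. The next lemma goes back to Dlab and Ringel [DR].

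**Lemma 1.** *Put $\eta_j=r_1\cdots r_{j-1}\alpha_j$. Every vertical root has the form $\pm w^l\eta_j$, and $w$ permutes the positive horizontal roots. For a fixed vertical root $\beta$, the numbers $\langle\varepsilon,\beta\rangle$, with $\varepsilon$ a positive horizontal root, are all nonnegative or all nonpositive.*

*Proof.* Applying (2) to $w=r_{\eta_j}r_1\cdots\widehat{r_j}\cdots r_N$ shows that $\langle\eta_j,x\rangle$ is the $j$-th coordinate of $x$. Taking $x=\delta$ shows that $\eta_j$ is vertical.

The $\eta_j$ are exactly the positive roots made negative by $w^{-1}$. So a $w$-orbit of roots changes sign if and only if it contains some $\pm\eta_j$. Horizontal orbits therefore do not change sign. Vertical orbits do, by the formula for $w^e$. Finally, $\langle\varepsilon,w^l\eta_j\rangle=-\langle\eta_j,w^{-l-1}\varepsilon\rangle\le0$. ∎

**Lemma 2.** *If $s$ is moving, then $\theta|_{V_s}\ne0$. The group $\langle z\rangle$ acts freely by conjugation on the moving simple elements, with finitely many orbits.*

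*Proof.* By (2), $V=V_s\oplus V_{\partial s}$, and each summand is the appropriate one-sided Euler orthogonal of the other. Neither contains $\delta$, so $\theta$ vanishes on neither. It follows that $w^{el}V_s\ne V_s$ for $l\ne0$, which gives freeness.

A shortest factorization of $\partial s$ contains a vertical reflection $r$. Moving it to the right by Hurwitz moves shows that $s\le wr=(wrw^{-1})w$. By Lemma 1, after conjugating by a power of $w$ we have $s\le r_{\eta_j}w=r_1\cdots\widehat{r_j}\cdots r_N$ for some $j$. These $N$ elliptic elements have finitely many prefixes. ∎

Thus $P_F$ is exactly the set of simple elements commuting with $z$. By uniqueness of normal forms, $F$ is the centralizer of $z$, and $F^+=F\cap G^+$ is generated by $P_F$. So $F$ is a sublattice of $G$, carrying the product order. In particular, *the set of indices at which a normal sequence lies in a given coset $gF$ is an interval.*

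Choose representatives $s_0$ for the orbits in Lemma 2, and define the *height* by $\operatorname{ht}(z^ls_0z^{-l})=l$. There are finitely many representatives, each with finitely many divisors. Hence, for moving $s\le s'$,
$$\operatorname{ht}(s')\approx\operatorname{ht}(s)\approx\operatorname{ht}(\partial s)\approx\operatorname{ht}(\Delta^{-1}s\Delta). \tag{4}$$

## 4. Heights do not drift

The point of the next result is that its error term does not depend on the length of $f$.

**Proposition 3.** *There is a homogeneous quasimorphism $\operatorname{tw}:F\to\mathbb R$ with $\operatorname{tw}(z)=1$ and the following property. If $f\in F^+$, and both $s$ and $H(fs)$ are moving, then $\nu(f)=0$ and*
$$\operatorname{ht}(H(fs))\approx\operatorname{tw}(f)+\operatorname{ht}(s).$$

*Proof.* **Step 1: horizontal roots.** Let $\varepsilon_{i,p}$ be the positive root of $\sigma_p\in F_i$. It is horizontal, because $\sigma_p$ commutes with $z$. By Lemma 1, $w\varepsilon_{i,p}=\varepsilon_{i,p+1}$. So $\delta_i=\sum_{p\bmod n_i}\varepsilon_{i,p}$ is a multiple of $\delta$.

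Distinct commuting reflections have orthogonal roots. Together with $w$-invariance and $(\varepsilon_{i,p},\delta_i)=0$, this gives
$$(\varepsilon_{i,p},\varepsilon_{i,q})=2[q\equiv p]-[q\equiv p-1]-[q\equiv p+1],$$
where brackets denote indicators and congruences are modulo $n_i$. By (3) and $\langle\delta_i,\varepsilon_{i',q}\rangle=0$, these values determine the Euler form on these roots. It is zero between different factors, and
$$\langle\varepsilon_{i,p},\varepsilon_{i,q}\rangle=[q\equiv p]-[q\equiv p-1].$$
Put $\varepsilon_i(a,b)=\varepsilon_{i,a+1}+\dots+\varepsilon_{i,b}$ for $a\le b$, and $\mu_{i,p}(x)=\langle\varepsilon_{i,p+1},x\rangle$. Then $h_i(a,b)$ has root $\varepsilon_i(a,b)$, and
$$\mu_{i,p}(\varepsilon_i(a,b))=[p\equiv a]-[p\equiv b]. \tag{5}$$

**Step 2: monotone maps.** Consider tuples $\psi=(\psi_i)$ of nondecreasing maps $\mathbb Z\to\mathbb Z$ with $\psi_i(p)\ge p$ and $\psi_i(p+n_i)=\psi_i(p)+n_i$. Define
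$$\Pi_\psi x=x-\sum_i\sum_{p\bmod n_i}\mu_{i,p}(x)\,\varepsilon_i(p,\psi_i(p)).$$
These operators are a linear version of perpendicular reduction [GL]. They fix $\delta$ and preserve $\theta$. By (5), $\mu_{i,q}(\Pi_\psi x)=\sum_{\psi_i(p)\equiv q}\mu_{i,p}(x)$, and therefore $\Pi_{\psi'}\Pi_\psi=\Pi_{\psi'\circ\psi}$.

For $h=h_i(a,b)$, let $\psi_h$ collapse each interval $[a,b]+ln_i$ in the $i$-th factor to its right endpoint, and fix everything else. Write $\Pi_h=\Pi_{\psi_h}$. We claim that
$$s\text{ and }H(hs)\text{ moving}\quad\Longrightarrow\quad \Pi_hV_{H(hs)}\subset V_s. \tag{6}$$
We have $H(hs)=hu$ with $u=s\wedge\partial h$. So $V_{H(hs)}$ is spanned by $\varepsilon_i(a,b)$, which $\Pi_h$ kills, and by roots $\beta$ with $r_\beta\le u$. Each such $\beta$ lies in $V_s$, and $hr_\beta$ begins a shortest factorization of $w$.

* If $\beta$ is vertical, then (2) gives $\sum_{a\le p<b}\mu_{i,p}(\beta)=0$. By Lemma 1 every summand vanishes, so $\Pi_h\beta=\beta$.
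* If $\beta$ is horizontal, then $r_\beta$ commutes with $z$, so it is a reflection atom of $F$. In the nested case of (NC), equation (5) gives $\Pi_h\beta=0$. In the other case, or if $r_\beta$ lies in another factor, $\Pi_h\beta=\beta$.

This proves (6).

**Step 3: rotation numbers.** Fix $i$ and put $n=n_i$. The half twist $\sigma_p$ carries $p$ to $p-1$ through one of the two collars bounded by the core circle, the same collar for every $p$. Put a base point on the boundary circle of the annulus in that collar.

Consider isotopy classes of simple arcs from the base point to a marked point or to the other boundary circle, where endpoints may slide. They carry the usual linear order by direction of departure, which $F_i$ preserves; see [SW]. The Dehn twist about the boundary circle containing the base point commutes with $F_i$, and its orbits are unbounded in both directions.

Lift the marked points to $\mathbb Z$. Let $\mathsf a_p$ be the arc running in the collar to $p$. Let $\mathsf b_p$ run in the collar to $p+\frac12$ and then cross straight to the other boundary. Then $\mathsf a_p<\mathsf b_p<\mathsf a_{p+1}$, and the boundary twist shifts indices by $n$. Poincaré's translation number gives a homogeneous quasimorphism $\operatorname{rot}_i$ on $F_i$, the fractional Dehn twist coefficient. It satisfies $\operatorname{rot}_i(f)\approx p/n$ whenever $\mathsf a_p\le f\mathsf a_0<\mathsf a_{p+1}$.

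By our choice of collar, $\sigma_p\mathsf a_p=\mathsf a_{p-1}$. Hence $h=h_i(a,b)$ sends $\mathsf a_b$ to $\mathsf a_a$. It fixes $\mathsf b_b$, and it fixes $\mathsf a_p$ and $\mathsf b_p$ for $p\notin[a,b]+n\mathbb Z$. In particular $h^{-1}[\mathsf a_a,\mathsf b_b]=[\mathsf a_b,\mathsf b_b]$. So the intervals $I_p=[\mathsf a_p,\mathsf b_p]$ satisfy
$$h^{-1}I_p\subset I_{\psi_h(p)}\qquad\text{for all }p. \tag{7}$$

Define constants $c_i$ by $\langle\delta_i,x\rangle\delta_i=-c_i\theta(x)\delta$, and put
$$\operatorname{tw}=c_0\nu+\sum_{i=1}^k c_i\operatorname{rot}_i .$$
Here $c_0$ is chosen so that $\operatorname{tw}(z)=1$, which is possible since $\nu(z)=e$.

**Step 4: conclusion.** Write $f=h_1\cdots h_l$ as a product of atoms of $F$. Put $s_{l+1}=s$ and $s_j=H(h_js_{j+1})$, so that $s_1=H(fs)$. If some $s_j$ lay in $F$, so would $s_1$. Hence all $s_j$ are moving. Since $h_j\le s_j$, each $h_j$ is elliptic, hence a reflection. Thus $\nu(f)=0$.

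Let $\psi=\psi_{h_l}\circ\dots\circ\psi_{h_1}$. By (6), $\Pi_\psi V_{s_1}\subset V_s$. By (7), $\psi_i(0)\approx-n_i\operatorname{rot}_i(f)$. By monotonicity and periodicity, $\psi_i(p)-p\approx\psi_i(0)$ for all $p$. Therefore $\varepsilon_i(p,\psi_i(p))=-\operatorname{rot}_i(f)\delta_i+O(1)$, and
$$\Pi_\psi x=-\operatorname{tw}(f)\,\theta(x)\,\delta+O(\|x\|)$$
uniformly in $f$.

For each of the finitely many $s_0$ of height zero, fix a vector in $V_{s_0}$ with $\theta=1$. Fix also a linear form that vanishes on $V_{s_0}$ and is $1$ on $\delta$. Let $x$ be the vector chosen for the orbit of $s_1$, and $\ell$ the form chosen for the orbit of $s$. Then $x+\operatorname{ht}(s_1)\delta\in V_{s_1}$, while $\ell-\operatorname{ht}(s)\theta$ vanishes on $V_s$. Hence
$$0=\ell(\Pi_\psi x)+\operatorname{ht}(s_1)-\operatorname{ht}(s)\approx-\operatorname{tw}(f)+\operatorname{ht}(s_1)-\operatorname{ht}(s).\qquad∎$$

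Since $z$ is central in $F$, homogeneity gives $\operatorname{tw}(fz^l)=\operatorname{tw}(f)+l$.

## 5. Twist coordinates

For $y\in G$, the set $F\cap[\Delta^{\inf y},y]$ is finite, nonempty and closed under joins. Its maximum $\lfloor y\rfloor$ is the greatest element of $F$ below $y$. Put $\lambda(y)=\nu(\lfloor y\rfloor)$. This function is order preserving, and $\lambda(y\Delta)=\lambda(y)+1$.

If $y\notin F$, then $s=H(\lfloor y\rfloor^{-1}y)$ is moving, by maximality. We then put $\operatorname{pr}(y)=\lfloor y\rfloor z^{\operatorname{ht}(s)}$. For $y\in F$ put $\operatorname{pr}(y)=y$. The map $\operatorname{pr}:G\to F$ is $F$-equivariant. Let $\pi=\operatorname{tw}\circ\operatorname{pr}$.

**Lemma 4.**

(a) *If $y\notin F$, then $\pi(y\Delta^l)\approx\pi(y)$ for all $l$.*

(b) *If $v\in F$, $v\le y$, and $s=H(v^{-1}y)$ is moving, then $y\notin F$, $\lambda(y)=\nu(v)$, and $\pi(y)\approx\pi(v)+\operatorname{ht}(s)$.*

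(c) *If $x\wedge y\notin F$ and $\lambda(x)\le\lambda(y)$, then $x\notin F$ and $\pi(x\wedge y)\approx\pi(x)$.*

*Proof.* (a) We have $\operatorname{pr}(yz)=\operatorname{pr}(y)$, and (4) handles $0\le l<e$.

(b) Clearly $y\notin F$. Write $\lfloor y\rfloor=vf$ with $f\in F^+$. Then $s=H(fH(\lfloor y\rfloor^{-1}y))$, and Proposition 3 applies.

(c) Put $v=\lfloor x\wedge y\rfloor$, $a=H(v^{-1}x)$ and $b=H(v^{-1}y)$. Then $s=a\wedge b=H(v^{-1}(x\wedge y))$ is moving.

Suppose that $a\in F$. Then $b$ is moving, so $\lambda(y)=\nu(v)$ by (b). On the other hand, $\partial a$ is a factor of the moving element $\partial s$, so it is a product of reflection atoms. Thus $\nu(a)=1$ and $\lambda(x)\ge\nu(va)>\lambda(y)$, a contradiction.

So $a$ is moving. By (4), $\operatorname{ht}(a)\approx\operatorname{ht}(s)$, and (b) finishes the proof. ∎

Choose a representative $g_\gamma$ of each coset $\gamma\in G/F$, and put
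$$\pi_\gamma(y)=\pi(g_\gamma^{-1}y),\qquad \lambda_\gamma(y)=\lambda(g_\gamma^{-1}y),\qquad \operatorname{pr}_\gamma(y)=g_\gamma\operatorname{pr}(g_\gamma^{-1}y).$$
The last map does not depend on the representative.

For $x,y\in G$, define the *switch time* $j_\gamma=\lambda_\gamma(y)-\lambda_\gamma(x)$. It lies in $[m,M]$. Applied to the normal sequence, Lemma 4(a),(c) gives
$$y_j\notin\gamma\quad\Longrightarrow\quad
\pi_\gamma(y_j)\approx\begin{cases}\pi_\gamma(x)&\text{if }j\le j_\gamma,\\ \pi_\gamma(y)&\text{if }j\ge j_\gamma.\end{cases} \tag{8}$$

Let $d$ be the word metric on $G$ for the finite generating set consisting of $P_F$ and the moving simple elements of height zero. Note that $\operatorname{len}(x^{-1}y)\le d(x,y)$.

**Lemma 5.**

(a) *If $y_{j_\gamma}\notin\gamma$, then $\pi_\gamma(x)\approx\pi_\gamma(y)$.*

(b) *The functions $\pi_\gamma$ are uniformly Lipschitz for $d$.*

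(c) *If $\operatorname{len}(x^{-1}y)\le r$ and $|\pi_\gamma(x)-\pi_\gamma(y)|\le r$ for all $\gamma$, then $d(x,y)$ is bounded in terms of $r$.*

(d) *For cosets $\beta\ne\gamma$, the set $\pi_\gamma(\beta)$ has uniformly bounded diameter. If $x\notin\beta\cup\gamma$, then $\pi_\gamma(x)\approx\pi_\gamma(\beta)$ or $\pi_\beta(x)\approx\pi_\beta(\gamma)$.*

The last assertion is the analogue of Behrstock's inequality [Be].

*Proof.* (a) This is (8) with $j=j_\gamma$.

(b) Let $s$ be any simple element. If $x$ and $xs$ both lie in $\gamma$, then $\pi_\gamma(xs)\approx\pi_\gamma(x)$, because $\operatorname{tw}$ is a quasimorphism. The same holds if neither lies in $\gamma$, by (a).

If only $x$ lies in $\gamma$, Lemma 4(b) gives $\pi_\gamma(xs)\approx\pi_\gamma(x)+\operatorname{ht}(s)$. If only $xs$ does, write $x\Delta=(xs)\partial s$ to get $\pi_\gamma(x)\approx\pi_\gamma(xs)+\operatorname{ht}(s)$. Now take $s$ to be a generator.

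(c) We may assume $x=1$. Put $u_i=y_{m+i}\Delta^{-m}$ for $0\le i\le l=M-m\le r$. The elements $s_i=u_{i-1}^{-1}u_i$ are simple. We bound $d(1,u_i)$ by induction, with all bounds depending on $r$.

If $s_i\in F$, it is a generator. Otherwise $\gamma=u_{i-1}F$ contains none of $u_i,\dots,u_l$. By the proof of (b) and Lemma 4(a), $\pi_\gamma(y)-\pi_\gamma(u_{i-1})-\operatorname{ht}(s_i)$ is bounded. The hypothesis, (b) and the induction hypothesis bound $\pi_\gamma(y)-\pi_\gamma(u_{i-1})$. So they bound $\operatorname{ht}(s_i)$, and hence $d(1,u_i)$. Finally $y=u_l\Delta^m$, and the coordinate for $\gamma=yF$ bounds $m$.

(d) The normal sequence between two points of $\beta$ stays in $\beta$, so (a) gives the first claim. For the second, take a normal sequence from $x$ to a point of $\beta$, and let $y_j$ be its first term in $\beta\cup\gamma$. The normal sequence from $x$ to $y_j$ is $(y_{\min(i,j)})_i$. It ends in one of the two cosets and misses the other. Apply (a). ∎

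**A quasi-tree.** Let $L$ be the Cayley graph of $F$ for the generating set $\{f:|\operatorname{tw}(f)|\le1\}$. Since $\operatorname{tw}(fz^l)=\operatorname{tw}(f)+l$, the map $\operatorname{tw}$ is a quasi-isometry from $L$ to $\mathbb R$. Let $L_\gamma$ be the copy of $L$ with vertex set $\gamma$.

By Lemma 5(a),(d), the sets $\operatorname{pr}_\gamma(\beta)\subset L_\gamma$ satisfy the three axioms of Bestvina, Bromberg and Fujiwara:

* They have uniformly bounded diameter.
* Among three distinct cosets, at most one sees the projections of the other two far apart.
* Two given cosets have far apart projections in only finitely many others.

By [BBF, Theorems A and B], $G$ acts isometrically on a quasi-tree $(\mathcal T,\rho)$ containing the $L_\gamma$ equivariantly as disjoint, isometrically embedded, totally geodesic subspaces. Moreover, the nearest point projection of $L_\beta$ to $L_\gamma$ is uniformly close to $\operatorname{pr}_\gamma(\beta)$.

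In particular $G\subset\mathcal T$ and $\rho\le Cd$. Let $\tau>0$ be the translation length of $z$ on $L$. By hyperbolicity, $\rho(1,z^l)\approx\tau|l|$. If $p\in\gamma$ and $\pi_\gamma(p)\approx\pi_\gamma(x)$, then $p$ is close to a point of $L_\gamma$ nearest to $x$. Hyperbolicity then gives
$$\rho(x,pz^l)\approx\rho(x,p)+\tau|l|. \tag{9}$$

## 6. Proof of Theorem B

### Paths in $G$

Fix $x,y\in G$. For each $j\in\mathbb Z$ choose $p_j,q_j\in y_j\langle z\rangle$ such that, for every $\gamma$,
$$\pi_\gamma(p_j)\approx\begin{cases}\pi_\gamma(x)&j\le j_\gamma\\ \pi_\gamma(y)&j>j_\gamma,\end{cases}
\qquad
\pi_\gamma(q_j)\approx\begin{cases}\pi_\gamma(x)&j< j_\gamma\\ \pi_\gamma(y)&j\ge j_\gamma.\end{cases} \tag{10}$$
For $\gamma\ne y_jF$, this is automatic by (8) and Lemma 4(a). For $\gamma=y_jF$, we arrange it by choosing the power of $z$, and we take $q_j=p_j$ unless $j=j_\gamma$.

By Lemma 5(c), $q_j$ is uniformly close to $p_{j+1}$. Likewise $p_j$ is close to $x$ for $j\le m$, and close to $y$ for $j>M$. Form the path
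$$x,\ p_m,\dots,q_m,\ p_{m+1},\dots,q_{m+1},\ \dots,\ p_M,\dots,q_M,\ y,$$
where $p_j$ is joined to $q_j$ by repeated right multiplication by $z$ or by $z^{-1}$. The points of this segment have *index* $j$. The steps of the path are uniformly bounded. We make the choices for $x=1$ and translate, so the paths are equivariant.

Define a clock by
$$T_x(p)=C_1\operatorname{len}(x^{-1}p)+\rho(x,p).$$
It is Lipschitz in $x$ and in $p$. Suppose that $q$ comes $l$ steps after $p$ on the path, and that $a$ of these steps change the index. By (1), the first term increases by $C_1a$. By (9), the second increases by at least $\tau(l-a)-C(a+1)$. Fixing $C_1$ large, we get
$$T_x(q)-T_x(p)\ge\tau l-C. \tag{11}$$
So the paths are uniform quasigeodesics, and
$$d(x,y)\le C\bigl(\operatorname{len}(x^{-1}y)+\rho(x,y)+1\bigr). \tag{12}$$

**Lemma 6.** *If $d(x,x'),d(y,y')\le1$, then each point $p$ of the path from $x$ to $y$ is uniformly close to the path from $x'$ to $y'$.*

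*Proof.* We have $x\Delta^{-1}\le x'\le x\Delta$, and similarly for $y'$. Hence $|j_\gamma-j'_\gamma|\le2$ and $\operatorname{len}(y_j^{-1}y_j')\le2$.

Call $\gamma$ *large* if $|\pi_\gamma(x)-\pi_\gamma(y)|>B$, where $B$ is a sufficiently large constant. By Lemma 5(a),(b), a large $\gamma$ contains both $y_{j_\gamma}$ and $y'_{j'_\gamma}$. So large cosets have distinct switch times on each path.

They also occur in the same order. Suppose that $j_\beta<j_\gamma$ but $j'_\beta>j'_\gamma$. Then (8) and Lemma 5(d) give $\pi_\gamma(x)\approx\pi_\gamma(\beta)\approx\pi_\gamma(y')\approx\pi_\gamma(y)$, with errors independent of $B$. This is impossible for large $B$.

We may assume that $p$ is not an endpoint. Let $j$ be its index. We choose $p'$ as follows.

* If $j=j_\gamma$ for a large $\gamma$, take $p'$ of index $j'_\gamma$ with $\pi_\gamma(p')\approx\pi_\gamma(p)$.
* Otherwise, let $j'$ be the least integer $\ge j-2$ that exceeds $j'_\beta$ for every large $\beta$ with $j_\beta<j$. Then $|j'-j|\le2$, and $j'\le j'_\beta$ for all the other large $\beta$. Take $p'=p'_{j'}$. This point is on the second path or close to one of its endpoints.

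In both cases $\operatorname{len}(p^{-1}p')\le4$. By (10), $\pi_\beta(p)\approx\pi_\beta(p')$ for every large $\beta$. For every other $\beta$, both values are within $B+C$ of $\pi_\beta(x)$. Lemma 5(c) now bounds $d(p,p')$. ∎

For $t<T_x(y)$, let $c_{xy}(t)$ be the first point of the path with $T_x\ge t$. For larger $t$, put $c_{xy}(t)=y$. Then $T_x(c_{xy}(t))\approx\min(t,T_x(y))$.

Let $p'$ be a point of the second path close to $c_{xy}(t)$, as given by Lemma 6. Since the clock is Lipschitz, $T_{x'}(p')\approx T_{x'}(c_{x'y'}(t))$. By (11), $p'$ is close to $c_{x'y'}(t)$. Thus $G$ is semihyperbolic.

### Passing to $A$

Let $X=AF$ be the union of the $F$-cosets that meet $A$.

**Lemma 7.** *If $x,y\in X$, their normal sequence stays in $X$, and both ends of each moving step lie in $A$. In particular, $X$ is closed under meets.*

*Proof.* The sequence determines a walk in the Bass–Serre tree of $A*_DF$: a moving step goes from $y_jF$ through $y_jA$ to $y_{j+1}F$. The walk begins and ends at neighbours of the vertex $A$. It never returns to an $F$-vertex that it has left. If it left a neighbour of $A$ in a direction away from $A$, it would have to return to that neighbour. So every moving step passes through the vertex $A$. Finally, $x\wedge y=y_0$. ∎

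The homomorphisms $\kappa_i=\nu_i-\nu_1$ vanish on $D$, so they extend to $G$ by zero on $A$. Define an $A$-equivariant retraction
$$R:X\to A,\qquad R(p)=p\prod_i\Delta_i^{-\kappa_i(p)} .$$
It commutes with right multiplication by $\Delta$. For $p,q\in X$ we claim that
$$|d(p,q)-d(Rp,Rq)|\le C\operatorname{len}(p^{-1}q)+C. \tag{13}$$
Each $\kappa_i$ is bounded on $P$ and vanishes on $\Delta$. If $pF\ne qF$, the normal sequence from $p$ to $q$ meets $A$. So $\kappa_i(p)$ and $\kappa_i(q)$ are both $O(\operatorname{len}(p^{-1}q))$, and (13) follows.

If $pF=qF$, put $b=\prod\Delta_i^{\kappa_i(p)}$. Then
$$(Rp)^{-1}Rq=b(p^{-1}q)b^{-1}\prod\Delta_i^{\kappa_i(p)-\kappa_i(q)}.$$
The last exponents are $O(\operatorname{len}(p^{-1}q))$, and $b$ takes finitely many values modulo the centre of $F$. This proves (13).

By (13), for $x,y\in A$ the paths $R\circ c_{xy}$ have bounded steps and fellow travel. It remains to show that they are quasigeodesics. Consider
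$$\Theta(u)=\sup(x^{-1}u)+\inf(u^{-1}y).$$
This function is $1$-Lipschitz, and $\Theta(u\Delta)=\Theta(u)$. We claim that $\Theta(Ry_j)=j$ for $m\le j\le M$. If $y_j\in A$, this follows from (1).

Otherwise, Lemma 7 gives $a<j<b$ with $y_a,y_b\in A\cap y_jF$. Put $f=y_a^{-1}y_b\in D\cap F^+$ and $f'=y_a^{-1}y_j=f\wedge\Delta^{j-a}$. Choose $i$ minimizing $\nu_i(f')$. Since $f'\notin D$,
$$\nu_i(f')<\max_l\nu_l(f')\le\min(j-a,\nu_i(f)).$$
So the $i$-th component $f_i'$ is neither $f_i$ nor $\Delta_i^{j-a}$. The element
$$u=y_j\prod_l\Delta_l^{\nu_i(f')-\nu_l(f')}$$
lies in $R(y_j)\langle\Delta\rangle$ and satisfies $u\le y_j$. The $i$-th component of $y_a^{-1}u$ is $f_i'$.

* If $u\le x\Delta^{j-1}$, then $u\le y_{j-1}$, so $f_i'\le\Delta_i^{j-a-1}$. By the normal form in $F_i$, this forces $f_i'=f_i$.
* If $u\Delta\le y$, then $u\Delta\le y_{j+1}$, so $f_i'\Delta_i\le f_i$. By the normal form in $F_i$, this forces $f_i'=\Delta_i^{j-a}$.

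Both are excluded. Hence $\sup(x^{-1}u)=j$ and $\inf(u^{-1}y)=0$, which proves the claim.

For points $p,q$ of indices $j,j'$, we now have $\operatorname{len}(p^{-1}q)\le|j-j'|\le d(Rp,Rq)$. By (13), $d(p,q)\le C\,d(Rp,Rq)+C$. So the paths $R\circ c_{xy}$ are uniform quasigeodesics for $d$. Their steps lie in a fixed finite subset of $A$, so $A$ is undistorted in $G$. All the estimates therefore hold in the word metric of $A$. This proves Theorem B. ∎

## 7. Cyclic products: proofs of Theorems C and A

Following Lee, let $A(n)=\langle\zeta\rangle\ltimes A^n$, where $\zeta$ shifts coordinates cyclically. With indices modulo $n$, conjugation by $(x_1,\dots,x_n)$ acts by
$$\zeta(u_1,\dots,u_n)\longmapsto\zeta(x_0^{-1}u_1x_1,\dots,x_{n-1}^{-1}u_nx_n).$$

**Lemma 8** ([Lee, §5]). *The elements $\zeta(u_1,\dots,u_n)$ and $\zeta(v_1,\dots,v_n)$ are conjugate under $A^n$ if and only if $u_1\cdots u_n$ and $v_1\cdots v_n$ are conjugate in $A$.*

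*Proof.* For one direction, multiply the coordinates. Conversely, if $x_0$ conjugates the first product to the second, put $x_i=u_i^{-1}x_{i-1}v_i$. Then $x_n=x_0$. ∎

### Proof of Theorem C

The first inequality is clear. For the second, choose $n$ with $|g^n|\le n(\lfloor t(g)\rfloor+1)$. Write $g^n=u_1\cdots u_n$ with $|u_i|\le t(g)+1$. Then $\Delta^{-r}\le u_i\le\Delta^r$ for an integer $r\le C(t(g)+1)$.

By Lemma 8, $\zeta(g,\dots,g)$ is conjugate to $\zeta(u_1,\dots,u_n)$ by some $(x_i)\in A^n$. Thus
$$x_{i-1}\Delta^{-r}\le gx_i\le x_{i-1}\Delta^r\qquad(i\bmod n).$$
Take the meet of these inequalities over all $i$. By Lemma 7, $x=x_1\wedge\dots\wedge x_n$ belongs to
$$Y=\{y\in X:\ y\Delta^{-r}\le gy\le y\Delta^r\}.$$
The set $Y$ is closed under meets, under right multiplication by $\Delta^{\pm1}$, and under left multiplication by $g$. So it contains the whole path in $G$ from $x$ to $gx$ constructed in §6.

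This path has bounded steps in the quasi-tree $\mathcal T$. By the bottleneck property of quasi-trees, one of its points $p$ is uniformly close to the midpoint of a geodesic $[x,gx]$. In a hyperbolic space, $g$ moves such a midpoint by at most its translation length plus a uniform constant. Since $\rho\le Cd$, we get $\rho(p,gp)\le C(t(g)+1)$.

Also $\operatorname{len}(p^{-1}gp)\le2r$, because $p\in Y$. By (12) and (13), the element $a=R(p)\in A$ satisfies $d(a,ga)\le C(t(g)+1)$. As $A$ is undistorted in $G$, this bounds $|a^{-1}ga|$ as required.

It follows that only finitely many conjugacy classes have $t$ below a given bound. Finally, $A$ is torsion-free, and its cyclic subgroups are undistorted by Theorem B. So $t(g)>0$ for $g\ne1$. ∎

### Proof of Theorem A

Let $c$ now denote the bicombing of $A$. Fix a finite ball $B\subset A$ about $1$ whose radius is at least $1$ and bounds the step and fellow travelling constants of $c$.

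Let $\Gamma_n$ be the graph with vertex set $\zeta B^n\subset A(n)$, in which two vertices are adjacent if they are conjugate by an element of $B^n$. It has $|B|^n$ vertices. It can be built in time $2^{O(n)}$ from one finite table, which lists the relations $b_1^{-1}b_2b_3=b_4$ in $B$.

Pad two given words with identity letters, so that they read $u_1\cdots u_n$ and $v_1\cdots v_n$. We claim that they are conjugate if and only if $\zeta(u_i)$ and $\zeta(v_i)$ lie in the same component of $\Gamma_n$.

The "if" direction is Lemma 8. Conversely, Lemma 8 gives $(x_i)\in A^n$ with $u_ix_i=x_{i-1}v_i$. Put $x_i(t)=c_{1,x_i}(t)$. The paths $x_{i-1}(t)$ and $u_ix_i(t)$ belong to the bicombing, and their corresponding endpoints are at distance at most $1$. Hence
$$x_{i-1}(t)^{-1}u_ix_i(t)\in B,\qquad x_i(t)^{-1}x_i(t+1)\in B .$$
So the conjugates of $\zeta(u_i)$ by $(x_i(t))$ form a path in $\Gamma_n$ ending at $\zeta(v_i)$. This is the Gersten–Short bicombing argument [GS], written in Lee's coordinates. A search in $\Gamma_n$ therefore decides conjugacy in time $2^{O(n)}$ and produces a conjugator.

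Finally, suppose that $h^m=g$. Then $t(h)\le|g|/m$, so by Theorem C, $h$ is conjugate to some $u$ with $|u|\le C|g|/m+C$. For each of these finitely many $u$, test whether $u^m$ is conjugate to $g$. If $g=x^{-1}u^mx$, output the root $x^{-1}ux$. If every test fails, $g$ has no $m$-th root. ∎

## References

- [AB] J. Alonso, M. Bridson, *Semihyperbolic groups*, Proc. London Math. Soc. 70 (1995).
- [Be] J. Behrstock, *Asymptotic geometry of the mapping class group and Teichmüller space*, Geom. Topol. 10 (2006).
- [BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [Ca] M. Calvez, *Euclidean Artin–Tits groups are acylindrically hyperbolic*, arXiv:2010.13145.
- [CC] R. Charney, J. Crisp, *Automorphism groups of some affine and finite type Artin groups*, Math. Res. Lett. 12 (2005).
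- [CP] R. Charney, D. Peifer, *The $K(\pi,1)$-conjecture for the affine braid groups*, Comment. Math. Helv. 78 (2003).
- [DR] V. Dlab, C. M. Ringel, *Indecomposable representations of graphs and algebras*, Mem. Amer. Math. Soc. 173 (1976).
- [Fr] N. Franco, *Conjugacy problem for subgroups with applications to Artin groups and braid type groups*, arXiv:math/0411322.
- [GL] W. Geigle, H. Lenzing, *Perpendicular categories with applications to representations and sheaves*, J. Algebra 144 (1991).
- [GS] S. Gersten, H. Short, *Rational subgroups of biautomatic groups*, Ann. of Math. 134 (1991).
- [HH] T. Haettel, J. Huang, *New Garside structures and applications to Artin groups*, arXiv:2305.11622.
- [HO] J. Huang, D. Osajda, *Metric systolicity and two-dimensional Artin groups*, arXiv:1710.05157.
- [IS] K. Igusa, R. Schiffler, *Exceptional sequences and clusters*, J. Algebra 323 (2010).
- [Lee] S. J. Lee, *Garside groups are strongly translation discrete*, arXiv:math/0411470.
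- [MM] H. Masur, Y. Minsky, *Geometry of the complex of curves II*, Geom. Funct. Anal. 10 (2000).
- [MS] J. McCammond, R. Sulway, *Artin groups of Euclidean type*, Invent. Math. 210 (2017).
- [PS] G. Paolini, M. Salvetti, *Proof of the $K(\pi,1)$ conjecture for affine Artin groups*, Invent. Math. 224 (2021).
- [SW] H. Short, B. Wiest, *Orderings of mapping class groups after Thurston*, Enseign. Math. 46 (2000).
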